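\documentclass[12pt]{amsart}
\usepackage{fullpage,url}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\kb}{{\overline k}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Birational equivalence of tori with abelian splitting field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to birational equivalence a family of algebraic tori, over a field of
characteristic $0$, which are split by an extension with Galois group
$\Z/2^n \times \Z/2$. Two of them are birational only if they are isomorphic, while
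exponentially many of them lie in one stable birational class. So birational
cancellation fails for tori with abelian splitting field, for instance over $\Q$ and
over every $p$-adic field.
\end{abstract}

\maketitle

The open part of a Del Pezzo surface of degree $6$ is a torsor under a two-dimensional
torus (see \cite{corn} and \cite{blunk} for the classification of these surfaces), and
all such tori are rational. In higher dimension the character lattice decides when two
tori are \emph{stably} birational \cite{vosk}, and Zariski's cancellation problem asks
whether stably birational tori of the same dimension are birational. Our main result,
Theorem \ref{main}, says that they need not be, even if they are isogenous and split by
an abelian $2$-extension.

\section{Preliminaries}

We first recall what is known about this problem; see \cite{kun2} for a survey. A torus
with cyclic splitting field is birational to a product of standard cyclotomic tori
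\cite{chistov}. Cancellation holds for tori with biquadratic splitting field
\cite{kun1}, and it fails for geometrically rational surfaces \cite{bctssd}. We know of
no published counterexample among tori. The special case which asserts that stably
rational tori are rational is Voskresenski\u{\i}'s conjecture. We do not decide that
case; see the end of Section \ref{conclusions}.

Our method is the Noether--Fano method, as used by Segre and Manin for cubic surfaces
\cite{manin}. The plan of estimating a linear system along the fibers and along the base
separately, by inversion of adjunction, comes from Pukhlikov \cite{pukhlikov}. The tori
we study are not simple and have large groups of birational automorphisms, so a linear
system must be untwisted before it can be estimated.

Throughout, $k$ has characteristic $0$, $\Gamma = {\rm Gal}(\kb/k)$, and a bar denotes
base extension to $\kb$. We use the following two facts about singularities of pairs.

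\begin{proposition} \label{facts}
(a) Let $f$ be a function regular at a point $P$ of a smooth variety over $\kb$, and
let $0 < c \le 1$ be rational. Spread these data out over a finitely generated ring.
Suppose that, for a dense set of reductions to characteristic $p$, we have
$f^{\lfloor c(q-1) \rfloor} \notin {\mathfrak m}_P^{[q]}$ for all powers $q$ of $p$,
where ${\mathfrak m}_P^{[q]}$ is generated by the $q$th powers of the elements of
${\mathfrak m}_P$. Then $c \dv f$ is log canonical at $P$.

(b) Let $D$ be a smooth prime divisor on a smooth variety $X$, and let $B$ be an
effective $\Q$-divisor not containing $D$. If $(D, B|_D)$ is klt, then $(X, D+B)$ is log
canonical near $D$.
\end{proposition}

{\em Proof:} Part (a) is Fedder's criterion together with the theorem that a pair of
dense $F$-pure type is log canonical \cite[\S\S 2--3]{hw}. Part (b) is
\cite[Theorem 5.50]{km}. $\blacksquare$

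\smallskip

Let $M$ be a lattice. We write $x^u$ for the monomial with exponent $u \in M$. For a
rational polytope $\Delta \subset M \otimes \R$ and $\nu \in \Hom(M,\R)$, put
$$
h_\Delta(\nu) = \max_{u \in \Delta} \langle u, \nu \rangle, \qquad
\|\Delta\| = \max \{ \lambda \ge 0 : \lambda u \in \Delta - \Delta
\text{ for some } u \in M \setminus \{0\} \}.
$$

\begin{lemma} \label{lct}
Let $\kappa$ be a field of characteristic $0$, and let $f \in \kappa[M]$ be nonzero with
exponents in $\Delta$. Then $({\rm Spec} \, \kappa[M], c \dv f)$ is klt for every
rational $c \ge 0$ with $c \|\Delta\| < 1$.
\end{lemma}

{\em Proof:} We may assume that $\kappa$ is algebraically closed and that $f$ is not a
monomial, so that $\|\Delta\| \ge 1$. It is enough to prove log canonicity for
$c = 1/\|\Delta\|$. Translations do not change the exponents of $f$, so we may work at
the identity. In any reduction to characteristic $p$, the quotient by
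${\mathfrak m}^{[q]}$ is the group algebra of $M/qM$. Let
$a = \lfloor c(q-1) \rfloor$. The exponents of $f^a$ lie in $a\Delta$, and
$\|a\Delta\| < q$, so they are distinct modulo $qM$. Hence
$f^a \notin {\mathfrak m}^{[q]}$ whenever the reduction of $f$ is nonzero, and
Proposition \ref{facts}(a) applies. $\blacksquare$

\smallskip

A \emph{divisorial valuation} of a function field over $\kb$ is a valuation
$w = e \ord_E$, where $e>0$ is rational and $E$ is a prime divisor on some normal model.
Given a nonzero differential form $\omega$ of top degree, we set
$$
A(w) = e (1 + \ord_E \omega),
$$
and we set $A = 0$ for the trivial valuation. If $w$ has a center on a smooth model on
which $\omega$ has no zeros or poles, then $A(w) \ge e$, with equality only if $E$ is a
divisor on that model. The restriction of $w$ to a subfield is divisorial or trivial. By
the ramification formula, $A(w)$ does not change if we extend $w$ to a finite extension
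and pull back $\omega$. On a torus, or a torsor under one, $\omega$ is always an
invariant form.

\begin{proposition} \label{key}
Let $K$ be a function field over $\kb$ with a top form $\omega_K$; the case $K = \kb$ is
allowed. Equip the fraction field of $K[M] = K[x_1^{\pm 1}, \ldots, x_r^{\pm 1}]$ with
the form $\omega = d\log x_1 \wedge \cdots \wedge d\log x_r \wedge \omega_K$. Let $w$ be
an integer-valued divisorial valuation of this field, and let $v = w|_K$. Then
$A(w) \ge A(v)$, and for every nonzero $f = \sum a_u x^u \in K[M]$ with exponents in
$\Delta$,
$$
w(f) \le \min_u w(a_u x^u) + \|\Delta\| \, \big( A(w) - A(v) \big).
$$
\end{proposition}

{\em Proof:} Write $\nu(u) = w(x^u)$. If $v$ is trivial and $\nu = 0$, then $w$ has a
center on ${\rm Spec} \, K[M]$ and $A(w)$ is its log discrepancy, so the claim is Lemma
\ref{lct}. In the two remaining cases we choose a discrete valuation ring $O$, with
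uniformizer $z$, and a split torus $\mathcal T$ over $O$.

If $v$ is trivial and $\nu \ne 0$, choose the basis of $M$ so that $w(x_1) > 0$ and
$w(x_i) = 0$ for $i>1$. Take $O = K[x_1]_{(x_1)}$ and $z = x_1$, and let $\mathcal T$
have coordinates $x_2, \ldots, x_r$.

If $v = e \ord_Z$, adjoin to $K$ an $e$th root $z$ of a uniformizer and extend $w$. Then
$w(z) = 1$, and $z$ is a uniformizer of the valuation ring $O$ of the extended $v$. Let
$\mathcal T$ be the torus with characters $x^u z^{-\nu(u)}$.

In both cases $w$ has a center on the special fiber ${\mathcal T}_0$, and $\omega$ is
$z^{A(v)}$ times a generator of the top forms with a logarithmic pole along
${\mathcal T}_0$. So the log discrepancy of $w$ for the log canonical pair
$({\mathcal T}, {\mathcal T}_0)$ is $A(w) - A(v)$, which is therefore nonnegative. Write
$f = z^b f_0$, where $f_0$ is regular on $\mathcal T$ and nonzero on ${\mathcal T}_0$.
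Then $w(z^b) = \min_u w(a_u x^u)$, and the exponents of $f_0|_{{\mathcal T}_0}$ lie in a
translate of $\Delta$. By Lemma \ref{lct} and Proposition \ref{facts}(b), the pair
$({\mathcal T}, {\mathcal T}_0 + c \dv f_0)$ is log canonical near ${\mathcal T}_0$
whenever $c\|\Delta\| < 1$. Thus $c \, w(f_0) \le A(w) - A(v)$ for all such $c$.
$\blacksquare$

\smallskip

Last, we normalize linear systems. Let $X$ be a torsor under a $k$-torus with character
lattice $M$, and suppose that some element of $\Gamma$ acts on $M$ as $-1$. Then
$k[X]^* = k^*$. Also $\Pic X$ embeds in $H^1(\Gamma,M)$, which is killed by $2$. Let
$\rho = (\rho_0 : \cdots : \rho_n) \colon X \dashrightarrow {\mathbb P}^n$ be a rational
map over $k$. The fixed divisor of the products $\rho_i \rho_j$ is twice a divisor, so
it is the divisor of some $q \in k(X)^*$, unique up to $k^*$. We define
$$
W_\rho = \sum_{i,j} \kb \cdot \rho_i \rho_j / q \ \subset \ \kb[X].
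$$
This space is $\Gamma$-stable and its elements have no common factor. Its
\emph{polytope}, the convex hull of the exponents of all its elements, is
$\Gamma$-stable, and in particular symmetric about $0$.

\section{Deep ideals: the basic construction}

Let $d \ge 4$ be a power of $2$, let $\zeta$ be a primitive $2d$th root of unity, and let
$R = \Z[\zeta]$. For $y = \sum_{i=0}^{d-1} y_i \zeta^i \in R$, put $|y| = \max |y_i|$.
We call a fractional ideal $\fa$ of $R$ \emph{deep} if
$$
|u\nu| \ge 8 \quad \text{for all nonzero } u \in \fa \text{ and } \nu \in \fa^{-1}.
$$
This depends only on the class of $\fa$.

\begin{proposition} \label{exist}
The proportion of ideal classes of $R$ which are deep tends to $1$ as $d \to \infty$.
\end{proposition}

{\em Proof:} Assume $d \ge 16$. If $\fa$ is not deep, then $\fa^{-1}$ is equivalent to an
integral ideal $u\fa^{-1}$ which divides a nonzero element $y = u\nu$ with $|y| \le 7$.
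There are fewer than $15^d$ such $y$. The mean of the squared absolute values of the
conjugates of $y$ is $\sum y_i^2 \le 49d$, so the norm of $y$ is at most
$(7\sqrt d)^d \le (2d)^d$. The prime $(1-\zeta)$ above $2$ is principal, and every other
prime has norm greater than $2d$. So $y$ has at most $d$ prime factors different from
$(1-\zeta)$, counted with multiplicity, and its divisors lie in at most $2^d$ classes.
Hence at most $30^d$ classes are not deep. On the other hand, the logarithm of the
relative class number of $R$ is asymptotic to $\frac14 d \log d$
\cite[Theorem 4.20]{wash}. $\blacksquare$

\begin{lemma} \label{chord}
Let $M = \fa$ be deep, and let $\Delta \ne \{0\}$ be a lattice polytope stable under
multiplication by $\zeta$. Let $h$ be the minimum of $h_\Delta$ on
$\Hom(M,\Z) \setminus \{0\}$. Then $h$ is a positive integer and $\|\Delta\| \le h/4$.
\end{lemma}

{\em Proof:} The different of $R$ is $dR$. So $\Hom(\fa,\Z) = \fa^{-1}$, with
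$\langle u, \nu \rangle = {\rm Tr}(u\nu)/d$ equal to the constant coefficient of $u\nu$.
It follows that $\max_j \langle \zeta^j u, \nu \rangle = |u\nu|$. If
$\lambda u \in \Delta - \Delta = 2\Delta$ with $u \in M$ nonzero, then $\Delta$ contains
all the points $\frac{\lambda}{2} \zeta^j u$. Hence
$h_\Delta(\nu) \ge \frac{\lambda}{2} |u\nu| \ge 4\lambda$ for all $\nu \ne 0$.
$\blacksquare$

\smallskip

Now fix a Galois extension $L/k$ with group
$G = \langle \sigma \rangle \times \langle \tau \rangle$, where $\sigma$ has order $2d$
and $\tau$ has order $2$. Let $V_1$ and $V_2$ be two copies of $\Q(\zeta)$. Let $\sigma$
act on both as $\zeta$, and let $\tau$ act as $1$ on $V_1$ and as $-1$ on $V_2$. These
are non-isomorphic irreducible representations of $G$. We will use several times that
\begin{equation} \label{signs}
\tau \text{ and } \sigma^d \tau \text{ act on } V_1 \oplus V_2 \text{ as } (1,-1)
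\text{ and } (-1,1).
\end{equation}
Given fractional ideals $\fa \subset V_1$ and $\fb \subset V_2$, and an $R$-linear map
$\eta \colon \fa/2\fa \to \fb/2\fb$, let $T(\fa,\fb,\eta)$ be the $k$-torus of dimension
$2d$ with character lattice
$$
M = \{ (a,b) \in \fa \oplus \tfrac12 \fb : 2b \bmod 2\fb = \eta(a \bmod 2\fa) \}.
$$
Every $G$-lattice of full rank in $V_1 \oplus V_2$ has this form, with $\fa$ its
projection to $V_1$ and $\fb$ its intersection with $V_2$. We call the torus \emph{deep}
if $\fa$ and $\fb$ are deep.

\begin{proposition} \label{stable}
If $\eta$ is an isomorphism, then $T(\fa,\fb,\eta) \times {\mathbb A}^{2d}$ is birational
to $T(\fa,\fb,0) \times {\mathbb A}^{2d}$.
\end{proposition}

{\em Proof:} This is the usual exchange argument for lattices in one genus, which goes
back to Roiter. Choose $(a,b) \in M$ such that $a$ generates $\fa/2\fa$. Then $2b$
generates $\fb/2\fb$. Put
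$$
M' = \fa \oplus \tfrac12 \fb, \qquad \Lambda' = Ra \oplus Rb, \qquad
\Lambda = \{ (ya, y'b) : y, y' \in R, \ y \equiv y' \bmod 2 \}.
$$
Then $2M' \subset M \subset M'$ and $2\Lambda' \subset \Lambda \subset \Lambda'$, and
$[M':M] = [\Lambda':\Lambda] = 2^d$. Also $\Lambda \subset M$, and
$m = [M':\Lambda'] = [M:\Lambda]$ is odd. So the formulas
$$
(p,p') \mapsto \big( p - p', \ mp + (1-m)p' \big), \qquad
(q',q) \mapsto \big( q + (1-m)q', \ q - mq' \big)
$$
define mutually inverse $G$-isomorphisms between $M \oplus \Lambda'$ and
$M' \oplus \Lambda$.

The lattice $M'$ is isomorphic to the character lattice of $T(\fa,\fb,0)$. The lattices
$Ra$ and $Rb$ are induced from rank one lattices of $\langle \sigma^d, \tau \rangle$, and
$\Lambda \cong R[\tau]$ is induced from a rank one lattice of $\langle \sigma^d \rangle$.
So the tori belonging to $\Lambda$ and $\Lambda'$ are products of Weil restrictions of
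one-dimensional tori. They are therefore rational, of dimension $2d$. $\blacksquare$

\section{Birational maps in the simple case}

We call a torus \emph{simple and deep} if its character lattice is a deep ideal, on which
the Galois group acts through a surjection onto $\langle \zeta \rangle$. The result of
this section will be applied both to the base and to the generic fiber of a fibration.

\begin{theorem} \label{simple}
Let $X$ and $X'$ be torsors under simple and deep tori over a field $k$ of
characteristic $0$. Every birational map $\varphi \colon X \dashrightarrow X'$ over $k$
is an isomorphism.
\end{theorem}

{\em Proof:} Let $\rho$ be a nonconstant $k$-rational map from $X$ to a projective space.
Let $W = W_\rho$ have polytope $\Delta$, and let $h$ be as in Lemma \ref{chord}. For a
prime divisor $E$ on any model of $\overline X$, put $\nu_E(u) = \ord_E x^u$ and
$$
c(E) = \ord_E \omega - \tfrac1h \ord_E W, \qquad \text{where }
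\ord_E W = \min_{f \in W} \ord_E f.
$$

\begin{lemma} \label{zeros}
We have $c(E) \ge 0$ for all $E$, with equality for the divisors on $\overline X$. If $E$
is not a divisor on $\overline X$ and $c(E) = 0$, then $h_\Delta(\nu_E) = h$.
\end{lemma}

{\em Proof of lemma:} Write $A = A(\ord_E) \ge 0$. Proposition \ref{key} with $K = \kb$
and Lemma \ref{chord} give $\ord_E W \le -h_\Delta(\nu_E) + hA/4$. So
$$
c(E) \ge \tfrac34 A - 1 + \tfrac1h h_\Delta(\nu_E).
$$
This settles the case $\nu_E \ne 0$. If $\nu_E = 0$, then $E$ has a center on
$\overline X$. Either $A \ge 2$, and then $c(E) > 0$, or $E$ is a divisor on
$\overline X$, and then $\ord_E \omega = \ord_E W = 0$. $\Box$

\smallskip

Identify the function fields of $X$ and $X'$ by $\varphi$, and let $W'$, $h'$, $c'$ be
the objects attached to the same map $\rho$ on $X'$. We claim that $c = c'$. By symmetry
we may assume $h' \ge h$. Write $W' = qW$ and $\omega' = r\omega$, and put
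$\psi = r^{h'}/q$. Then for all $E$,
$$
0 \le h' c'(E) = h' \ord_E \omega - \ord_E W + \ord_E \psi.
$$
Taking $E$ on $\overline X$ shows that $\psi \in \kb[X]$. Next take for $E$ the toric
boundary divisor of a cocharacter $\nu$ with $h_\Delta(\nu) = h$. We get
$\langle u, \nu \rangle \ge h' - h \ge 0$ for every exponent $u$ of $\psi$. The set of
these $\nu$ is Galois-stable, so it is stable under $-1$ and spans the cocharacter space.
Hence $\psi$ is constant and $h' = h$, which proves the claim.

Now suppose that some prime divisor $E$ on $\overline{X'}$ is not a divisor on
$\overline X$. By the claim and the lemma, $\nu = \nu_E$ is nonzero and minimizes
$h_\Delta$, for \emph{every} choice of $\rho$. For nonzero $u \in \fa$, the span of the
monomials with exponents $\zeta^j u$ is defined over $k$. It gives a map $\rho$ with
$h_\Delta(\nu') = 2|u\nu'|$. Therefore $|u\nu| \le |u\nu'|$ for all nonzero $u \in \fa$
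and $\nu' \in \fa^{-1}$. Let $\epsilon \in R^*$ have infinite order, replace $u$ by
$\epsilon^j u$, and take $\nu' = \epsilon^{-j} \nu$. We find that
$|\epsilon^j u \nu| \le |u\nu|$ for all $j$, which is absurd.

By symmetry, $\overline X$ and $\overline{X'}$ have the same prime divisors. Both are
normal and affine, so they have the same coordinate ring. $\blacksquare$

\section{Untwisting by shears}

Let $T = T(\fa,\fb,\eta)$ be deep, with character lattice $M$. For $i = 1,2$, let $M_i$
be the projection of $M$ to $V_i$, and let $N_i = \Hom(M_i,\Z)$. Let $F_i \subset T$ be
the subtorus with character lattice $M_i$, and let
$$
\pi_i \colon T \to S_i = T/F_i
$$
be the quotient map. The character lattice of $S_i$ is $M \cap V_j$, where $j \ne i$. By
\eqref{signs} it lies between $2M_j$ and $M_j$. Since the prime above $2$ is principal,
the four tori $F_i$ and $S_i$ are simple and deep.

A \emph{shear along $F_i$} is a birational automorphism of $T$ of the form
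$$
t \mapsto s(\pi_i(t)) \cdot t, \qquad s \in F_i(k(S_i)).
$$
The following result supplies the shears that we need.

\begin{proposition} \label{torsors}
For $i = 1,2$, an $F_i$-torsor over $S_i$ is determined up to isomorphism by its generic
fiber. Moreover, every $\Gamma$-invariant element of $N_i \otimes \Div \overline{S_i}$ is
the divisor of an element of $F_i(k(S_i)) = (N_i \otimes \kb(S_i)^*)^\Gamma$.
\end{proposition}

{\em Proof:} Drop the index $i$, and let $P$ be the character lattice of $S$. As
$\Pic \overline S = 0$, the torsors are classified by
$H^1(\Gamma, N \otimes \kb[S]^*)$, and we have an exact sequence
$$
0 \to N \otimes \kb[S]^* \to N \otimes \kb(S)^* \to N \otimes \Div \overline S \to 0.
$$
So both statements follow if
$H^1(\Gamma, N \otimes \kb[S]^*) \to H^1(\Gamma, N \otimes \kb(S)^*)$ is injective.

Since $\kb[S]^* = \kb^* \oplus P$, an element of the kernel has components
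$\xi_0 \in H^1(k,F)$ and $\xi_1 \in H^1(\Gamma, N \otimes P)$. Let $\Gamma_0$ be the
kernel of the action of $\Gamma$ on $P$. Order $P$ lexicographically. The leading
exponent is a $\Gamma_0$-equivariant homomorphism $\kb(S)^* \to P$ which extends the
projection $\kb[S]^* \to P$. So $\xi_1$ restricts to zero on $\Gamma_0$. By
\eqref{signs}, $(N \otimes P)^{\Gamma_0} = 0$, and the inflation-restriction sequence
gives $\xi_1 = 0$. Then the torsor $\xi_0$ has a $k(S)$-point. As $S(k)$ is dense in $S$,
it has a $k$-point, so $\xi_0 = 0$. $\blacksquare$

\smallskip

We can now describe all the fibrations of $T$ with uniruled fibers.

\begin{theorem} \label{untwist}
Let $T$ be deep, and let $\rho \colon T \dashrightarrow {\mathbb P}^n$ be a rational map
over $k$ which is constant on the members of a covering family of rational curves on
$\overline T$. Then there is a composition $\beta$ of shears such that
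$\rho \circ \beta$ factors through $\pi_1$ or $\pi_2$.
\end{theorem}

{\em Proof of theorem:} Let $\Delta_i$ be the projection to $V_i \otimes \R$ of the
polytope of $W = W_\rho$, and let $h_i$ be the minimum of $h_{\Delta_i}$ on
$N_i \setminus \{0\}$. If $\Delta_i = \{0\}$, then $\rho$ factors through $\pi_i$. Assume
that this does not happen for any $\rho \circ \beta$. Then $h_1$ and $h_2$ are always
positive integers. We replace $\rho$ by a map $\rho \circ \beta$ for which
$\min(h_1,h_2)$ is as small as possible. The argument is symmetric in the two indices, so
suppose that the minimum is $h_1$. Write $S = S_1$ and $P = M \cap V_2$.

For $f \in \kb[T]$ and $u \in M_1$, let $f_u$ be the component of $f$ of weight $u$ under
$F_1$. For a prime divisor $Z$ on $\overline S$, write $\ord_Z$ also for the order along
$\pi_1^{-1}(Z)$, and define
$$
m_Z(\nu) = \min \{ \ord_Z f_u + \langle u, \nu \rangle : f \in W, \ u \in M_1 \},
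\qquad \nu \in N_1.
$$

\begin{lemma} \label{normal}
After composing $\rho$ with a shear along $F_1$, which does not change $\Delta_1$, we may
assume that $m_Z(\nu) \le 0$ for all $Z$ and all $\nu \in N_1$.
\end{lemma}

{\em Proof of lemma:} The function $m_Z$ is concave, and $m_Z(0) = 0$ because $W$ has no
common factor. It differs from $-h_{\Delta_1}$ by a bounded amount, so it has a maximum
on $N_1$. For all but finitely many $Z$ it equals $-h_{\Delta_1}$. Also
$m_{\gamma Z}(\gamma \nu) = m_Z(\nu)$ for $\gamma \in \Gamma$.

We choose a maximum point $\nu_Z \in N_1$ of each $m_Z$, taking $\nu_Z = 0$ when
possible. This can be done $\Gamma$-equivariantly. Indeed, if the stabilizer of $Z$ acts
nontrivially on $N_1$, then its image is a nontrivial subgroup of
$\langle \zeta \rangle$, which contains $-1$. In that case $m_Z$ is even and concave, so
$\nu_Z = 0$.

By Proposition \ref{torsors}, $\sum \nu_Z \otimes Z$ is the divisor of some
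$s \in F_1(k(S))$. Pulling back by the corresponding shear multiplies $f_u$ by a function
on $\overline S$ of order $\langle u, \nu_Z \rangle$ along $Z$. The shear is an
automorphism of the generic fiber of $\pi_1$, so the fixed divisor of the pullback of $W$
is $\sum m_Z(\nu_Z) \pi_1^{-1}(Z)$. To normalize, we divide by an element of $k(T)$ with
this divisor. That element has a weight under $F_1$, which is $\Gamma$-invariant and hence
zero. So $\Delta_1$ is unchanged, and $m_Z$ is replaced by
$m_Z(\nu + \nu_Z) - m_Z(\nu_Z) \le 0$. $\Box$

\smallskip

By the minimality of $h_1$, we still have $h_1 \le h_2$ after this shear.

Choose $f \in W$ in which all exponents of $W$ occur, and let $g \in \kb[S]$ be a general
linear combination of the products $f_u f_{-u}$. The Newton polytope of $g$ is
$2\Delta_2$. To see this, note first that it is contained in $2\Delta_2$. If $b$ is a
vertex of $\Delta_2$, then $f$ has an exponent $(u,b)$, and by \eqref{signs} also the
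exponent $(-u,b)$. So $2b$ is an exponent of $f_u f_{-u}$, and hence of $g$.

\begin{lemma} \label{effective}
For every prime divisor $E$ on any model of $\overline T$, the number
$$
c(E) = \ord_E \omega - \frac{2}{h_1} \ord_E W +
\Big( \frac{1}{h_1} - \frac{1}{h_2} \Big) \ord_E g
$$
is nonnegative.
\end{lemma}

{\em Proof of lemma:} Let $w = \ord_E$, and let $v$ be its restriction to $\kb(S)$. Put
$A = A(w)$, $A_2 = A(v)$ and $A_1 = A - A_2$. These are nonnegative integers by
Proposition \ref{key}, since $\overline T \cong \overline{F_1} \times \overline S$. Let
$\nu \in \Hom(M,\Z)$ be given by the values of $w$ on monomials, and let $\mu = \nu|_P$.
Finally, let $w^\flat$ be the minimum of $w(f'_u)$ over $f' \in W$ and $u \in M_1$.

Proposition \ref{key} with $K = \kb(S)$ and Lemma \ref{chord} give
\begin{equation} \label{fiber}
w(W) \le w^\flat + \tfrac14 h_1 A_1.
\end{equation}
By the definition of $g$ we have $v(g) \ge 2 w^\flat$. Since $P \subset M_2$, Proposition
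\ref{key} on $\overline S$, with $K = \kb$, and Lemma \ref{chord} give
$$
v(g) \le -2 h_{\Delta_2}(\mu) + \tfrac12 h_2 A_2.
$$
Combining these three inequalities, we obtain
$$
c(E) = A - 1 + \frac{v(g) - 2w(W)}{h_1} - \frac{v(g)}{h_2}
\ \ge \ \frac{A}{2} - 1 + \frac{h_{\Delta_2}(2\mu)}{h_2}.
$$
As $2M_2 \subset P$, we have $2\mu \in N_2$. So $c(E) \ge 0$ if $\mu \ne 0$ or $A \ge 2$.

Suppose then that $\mu = 0$ and $A \le 1$. In this case $\nu \in N_1$, and $v$ has a
center on $\overline S$, so $v(g) \ge 0$. Since $h_1 \le h_2$, it follows that
$$
c(E) \ge A - 1 - \frac{2}{h_1} w(W).
$$
There are three cases.

If $v$ is nontrivial, then $A = A_2 = 1$ and $A_1 = 0$, and $v = \ord_Z$ for a prime
divisor $Z$ on $\overline S$. By \eqref{fiber} and Lemma \ref{normal},
$w(W) \le w^\flat = m_Z(\nu) \le 0$. So $c(E) \ge 0$.

If $v$ is trivial and $\nu \ne 0$, then $w^\flat = -h_{\Delta_1}(\nu) \le -h_1$. By
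\eqref{fiber}, $c(E) \ge 1 + A/2$.

If $v$ is trivial and $\nu = 0$, then $w$ has a center on $\overline T$. So $A = 1$, $E$
is a divisor on $\overline T$, and $w(W) = 0$. Again $c(E) \ge 0$. $\Box$

\smallskip

Let $Y$ be a smooth projective model of $\overline T$ on which $\rho$ is a morphism, and
let $H = \rho^* {\mathcal O}(2)$. Then $H$ is linearly equivalent to
$-\sum (\ord_E W) E$, where $E$ runs over the prime divisors of $Y$. By Lemma
\ref{effective}, $K_Y + \frac{2}{h_1} H$ is $\Q$-linearly equivalent to the effective
divisor $\sum c(E) E$. So it has nonnegative degree on a general member $C$ of the given
covering family. But $H \cdot C = 0$, and $K_Y \cdot C \le -2$ because $C$ is a free
rational curve. This contradiction proves the theorem. $\blacksquare$

\section{Other results and conclusions} \label{conclusions}

Theorem \ref{untwist} shows at once that a deep torus is not birational to any fibration
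with uniruled fibers of dimension less than $d$. In particular it is not ruled. Together
with Theorem \ref{simple}, it determines all birational maps between deep tori.

\begin{proposition} \label{factor}
Every birational map $\varphi \colon T \dashrightarrow T'$ of deep tori over $k$ is a
composition of shears of $T$ followed by an isomorphism of $k$-varieties $T \to T'$.
\end{proposition}

{\em Proof:} Apply Theorem \ref{untwist} to $\pi_1' \circ \varphi$. After composing
$\varphi$ with shears, we have $\pi_1' \circ \varphi = \alpha \circ \pi_i$ for some $i$
and some dominant map $\alpha \colon S_i \dashrightarrow S_1'$. Both of these tori have
dimension $d$, and $k(S_1')$ is algebraically closed in $k(T')$, so $\alpha$ is
birational. By Theorem \ref{simple} it is an isomorphism. The character lattice of a
torus is its group of geometric units modulo constants, and $V_1 \not\cong V_2$, so
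$i = 1$. We identify $S = S_1$ with $S_1'$ by $\alpha$.

Now $\varphi$ gives a birational map between the generic fibers of $\pi_1$ and $\pi_1'$.
These are torsors under $F_1$ and $F_1'$, which remain simple and deep over $k(S)$. By
Theorem \ref{simple} over $k(S)$, this map is an isomorphism. It takes units to units, so
it is equivariant for an isomorphism of tori $F_1 \to F_1'$. The latter is given by a
Galois-equivariant map of lattices, so it is defined over $k$.

Thus $T$ and $T'$ are $F_1$-torsors over $S$ with isomorphic generic fibers. By
Proposition \ref{torsors} there is an isomorphism of torsors $\theta \colon T \to T'$.
Then $\theta^{-1} \circ \varphi$ is an automorphism of the generic fiber as a torsor,
which is a shear along $F_1$. $\blacksquare$

\smallskip

We collect our results in the following statement.

\begin{theorem} \label{main}
Let $k$ be a field of characteristic $0$, let $d$ be a sufficiently large power of $2$,
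and let $L/k$ be a Galois extension with group $\Z/2d \times \Z/2$. Then deep tori split
by $L$ exist, and they have the following properties.

\begin{enumerate}

\item Two deep tori $T(\fa,\fb,\eta)$ and $T(\fa',\fb',\eta')$ are birational over $k$ if
and only if they are isomorphic. This happens if and only if there are
$y, z \in \Q(\zeta)^*$ with $y\fa = \fa'$, $z\fb = \fb'$ and
$\eta' \circ y = z \circ \eta$.

\item The group of birational automorphisms of a deep torus is generated by its
automorphisms as a variety and its shears.

\item There are at least $2^{d/2}/d$ isogenous tori of dimension $2d$, split by $L$,
which are pairwise non-birational over $k$, but whose products with
${\mathbb A}^{2d}$ are all birational over $k$.

\end{enumerate}
\end{theorem}

{\em Proof of theorem:} Existence is Proposition \ref{exist}. Tori which are isomorphic
as varieties have isomorphic character lattices, and the $G$-automorphisms of
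$V_1 \oplus V_2$ are the pairs of scalars $(y,z)$. So (1) and (2) follow from Proposition
\ref{factor}.

For (3), fix a deep ideal $\fa$, and consider the tori $T(\fa,\fa,\eta)$ with
$\eta \in (R/2R)^*$. By Proposition \ref{stable}, their products with
${\mathbb A}^{2d}$ are birational. By (1), their birational classes correspond to the
cosets of the image of $R^*$ in $(R/2R)^*$, a group of order $2^{d-1}$. Every unit of $R$
is a power of $\zeta$ times a unit of $R^+ = \Z[\zeta + \zeta^{-1}]$
\cite[Corollary 4.13]{wash}. Since $\zeta^d \equiv 1 \bmod 2$ and $(R^+/2R^+)^*$ has
order $2^{d/2-1}$, the image of $R^*$ has order at most $d \cdot 2^{d/2-1}$.
$\blacksquare$

\smallskip

Extensions $L/k$ as in the theorem exist for every $d$ when $k$ is a number field, a
$p$-adic field, ${\mathbb C}(t)$ or ${\mathbb C}((s))((t))$.

One pair of examples is especially easy to describe. Let $F$ be the torus whose character
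lattice is a deep ideal $\fa \subset V_1$. Let $k'$ be the quadratic extension of $k$
fixed by $\sigma$, and let $F'$ be the quadratic twist of $F$ by $k'$. Then
$T(\fa,\fa,1)$ is the Weil restriction $R_{k'/k}(F_{k'})$, and
$T(\fa,\fa,0) = F \times F'$. These two tori are stably birational and not birational.

Our argument needs the ideals to be deep, and principal ideals never are. For invertible
$\eta$ the tori $T(R,R,\eta)$ are stably rational, by Proposition \ref{stable}. We have
not been able to decide whether they are all rational, so this paper does not settle
Voskresenski\u{\i}'s conjecture for abelian splitting fields.

\begin{thebibliography}{BCSS85}

\bibitem[BCSS85]{bctssd} A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and
P. Swinnerton-Dyer, Vari\'et\'es stablement rationnelles non rationnelles,
{\em Ann. of Math.} 121 (1985), 283--318.

\bibitem[Blu10]{blunk} M. Blunk, Del Pezzo surfaces of degree 6 over an arbitrary field,
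{\em J. Algebra} 323 (2010), 42--58.

\bibitem[Chi76]{chistov} A. L. Chistov, Birational equivalence of tori with a cyclic
splitting field, {\em Zap. Nauchn. Sem. LOMI} 64 (1976), 153--158.

\bibitem[Cor05]{corn} P. Corn, Del Pezzo surfaces of degree 6, {\em Math. Res. Lett.} 12
(2005), 75--84.

\bibitem[HW02]{hw} N. Hara and K.-i. Watanabe, F-regular and F-pure rings vs. log
terminal and log canonical singularities, {\em J. Algebraic Geom.} 11 (2002), 363--392.

\bibitem[KM98]{km} J. Koll\'ar and S. Mori, {\em Birational geometry of algebraic
varieties}, Cambridge University Press, 1998.

\bibitem[Kun78]{kun1} B. \`E. Kunyavski\u{\i}, On tori with a biquadratic splitting
field, {\em Math. USSR-Izv.} 12 (1978), 536--542.

\bibitem[Kun07]{kun2} B. \`E. Kunyavski\u{\i}, Algebraic tori --- thirty years after,
arXiv:0712.4061.

\bibitem[Man74]{manin} Yu. I. Manin, {\em Cubic forms: algebra, geometry, arithmetic},
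North-Holland, 1974.

\bibitem[Puk05]{pukhlikov} A. V. Pukhlikov, Birational geometry of Fano direct products,
{\em Izv. Math.} 69 (2005), 1225--1255.

\bibitem[Vos98]{vosk} V. E. Voskresenski\u{\i}, {\em Algebraic groups and their
birational invariants}, Transl. Math. Monogr. 179, Amer. Math. Soc., 1998.

\bibitem[Was97]{wash} L. C. Washington, {\em Introduction to cyclotomic fields}, second
edition, Springer, 1997.

\end{thebibliography}

\end{document}
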